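\documentclass[envcountsame]{llncs}
\usepackage{amsmath,amssymb}
\usepackage[utf8]{inputenc}

\begin{document}
\spnewtheorem{fact}[theorem]{Fact}{\bfseries}{\itshape}

\title{Constant-factor approximation algorithms for bounded-degree $k$-MST and minimum-degree $k$-trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\pagestyle{plain}
\maketitle

\begin{abstract}
We consider the problem of finding a cheapest tree that contains at least $k$ terminals and has degree at most $b_v$ at each vertex $v$. We give a deterministic polynomial-time algorithm that exceeds the optimum cost and the degree bounds by constant factors only. In particular, Minimum-degree Steiner $k$-Tree has a constant-factor approximation, where the best guarantee we know of was polylogarithmic. Both results come from a Lagrangian-multiplier-preserving (LMP) algorithm for the prize-collecting version. It combines the pruning principle of Byrka, Lewandowski and Moldenhauer~\cite{BLM} with a priced form of the local search of F\"urer and Raghavachari~\cite{FR}.
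\end{abstract}

\section{Introduction}

Two side constraints appear throughout network design. A \emph{quota} asks the network to reach any $k$ of the terminals, and so lets it skip outliers. \emph{Degree bounds} limit the number of links at a node. For trees, each constraint alone has been approximable within constant factors for many years.

This paper imposes both. In \emph{Bounded-degree Steiner $k$-Tree} we are given an undirected graph $G=(V,E)$ with $n$ vertices, edge costs $c\ge0$, integer bounds $b_v\ge1$, a set of terminals and a number $k$. We look for a cheapest tree with at least $k$ terminals and with $\deg(v)\le b_v$ for all $v$. We assume that such a tree exists and denote its cost by $OPT$. If all vertices are terminals, this is bounded-degree $k$-MST. In \emph{Minimum-degree Steiner $k$-Tree} there are no costs, and the maximum degree is minimized.

The two constraints interact badly. An overloaded vertex can be repaired by cutting off its lightest branches. But overloaded vertices may be nested, and then a constant fraction of the terminals is lost on every level of the nesting.

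\subsection{Previous work}
Without degree bounds, the first constant factor for $k$-MST is due to Blum, Ravi and Vempala~\cite{BRV}. Garg~\cite{Garg} reached the ratio~$2$, and a recent preprint gives $1.94281$~\cite{New}. Chudak et al.~\cite{CRW} explained how such results follow from the LMP property of the moat-growing algorithm of Goemans and Williamson~\cite{GW}. Byrka, Lewandowski and Moldenhauer~\cite{BLM} obtained this property for node-weighted planar graphs, which led to a constant factor for $k$-MST in that setting~\cite{BLS}.

Without a quota, F\"urer and Raghavachari~\cite{FR} find spanning and Steiner trees whose maximum degree is within one of the optimum $\Delta^*$. K\"onemann and Ravi~\cite{KR} handled costs by putting prices on vertices. Iterative relaxation gives additive degree violations together with cost guarantees~\cite{SL,LS}.

Much less is known for the combination. Khandekar, Kortsarz and Nutov~\cite{KKN} approximate the minimum degree of a $k$-tree within $\tilde O(\sqrt k)$, even in digraphs. Kortsarz and Nutov~\cite{KN} reduced the undirected problem to Minimum-degree Group Steiner Tree. With the algorithm of Guo et al.~\cite{Guo} this gives the ratio $O(\log^3n)$ in quasi-polynomial time. The usual LP techniques do not give a constant: threshold rounding multiplies the penalties, and grouping terminals by their LP values loses a logarithm. To our knowledge no constant factor was known, even without costs. Table~\ref{tab} collects these results.

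\begin{table}
\centering
\begin{tabular}{|l|c|c|}
\hline
 & \textbf{Degree only} & \textbf{Cost ratio, degree}\\ \hline
Spanning tree & $\Delta^*+1$ \cite{FR} & $1,\ b_v+1$ \cite{SL}\\ \hline
Steiner tree & $\Delta^*+1$ \cite{FR} & $2,\ b_v+3$ \cite{LS}\\ \hline
Steiner $k$-tree & $\tilde O(\sqrt k)\,\Delta^*$ \cite{KKN} & \\
 & $O(\log^3 n)\,\Delta^*$, quasi-poly.\ \cite{KN,Guo} & \\
 & $\mathbf{51\Delta^*+2}$ & $\mathbf{375,\ 102\,b_v+4}$\\ \hline
\end{tabular}
\smallskip
\caption{Guarantees for trees with degree constraints. New bounds are in bold.}
\label{tab}
\end{table}

\subsection{Our contribution}
We give an LMP algorithm for the prize-collecting problem that violates the degree bounds by a constant factor (Theorem~\ref{thm:lmp}). From it we derive a $52$-approximation for Minimum-degree Steiner $k$-Tree and a constant bicriteria approximation for the version with costs (Theorem~\ref{thm:main}). This determines the approximability of both problems up to the values of the constants, which we have not optimized. Indeed, a degree ratio below $3/2$ would decide Hamiltonian Path, and the version with costs contains the APX-hard Steiner Tree problem.

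The starting point is the pruning principle of~\cite{BLM}, which refines that of~\cite{GW}: a moat either stays away from the solution, or it is taken into the solution and pays for the connections it helped to buy. Connection costs and penalties can then be charged separately. Taking in every moat that the solution touches may create large degrees. We show that, when moats are grown from scaled-down penalties, the principle survives with degree three (Lemma~\ref{lem:moat}).

Next, we put a price on each saturated vertex, which bounds the loss caused by freeing one of its slots. The prices come from a weighted version of the chains of swaps in~\cite{FR}. We search over spanning forests and restart whenever a convex potential of the components can be increased, an idea taken from Svensson's work on the asymmetric TSP~\cite{Sve}. The step from penalties to a quota follows~\cite{CRW}.

\section{The LMP algorithm with degree bounds}

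In this section the costs $c$ and the penalties $\pi_v$ are non-negative integers. A tree $T$ pays $c(T)+\pi(V\setminus T)$. Equivalently, we want its \emph{surplus}
\[\phi(T)=\pi(T)-c(T)\]
to be large. Put $B_v=51b_v+2$, so that $B_v\ge53$.

A tree $K$ is \emph{pruned} if none of its subtrees has a larger surplus. A best subtree can be found by dynamic programming~\cite{JMP}. A \emph{branch} at $v\in K$ is a component of $K-v$ together with its edge to $v$. Its \emph{gain} is its total penalty minus its cost, including that edge. Thus $\phi(K)$ is $\pi_v$ plus the sum of the gains at~$v$.

Let $K[p,q]$ be the path of $K$ between $p\ne q$. Deleting its edges leaves one component $K_y$ for each vertex $y$ of the path. The \emph{saving} of the path is
\[
s(p,q)=\phi(K_p)+\phi(K_q)-\phi(K)=c(K[p,q])-\sum_{y\ne p,q}\phi(K_y).
\]

A \emph{stub} at a vertex stands for the end of an edge to be attached there. A vertex may carry several stubs.

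\begin{fact}\label{fact}
Let $K$ be a pruned tree with degrees at most $B_v$.
\begin{enumerate}
\item[(a)] All gains are non-negative, and the gains at a vertex sum to at most $\phi(K)$.
\item[(b)] $s(p,q)\le\phi(K)$, and $s(p,q)\le s(p,y)+s(y,q)$ for $y$ interior to $K[p,q]$.
\item[(c)] The branch at $p$ that contains $q$ has gain $\phi(K_q)-s(p,q)$.
\item[(d)] Given at most three stubs on $K$, some subtree of surplus at least $\frac{13}{14}\phi(K)$ contains them and has degrees at most $B_v$ with the stubs counted.
\end{enumerate}
\end{fact}
\begin{proof}
Deleting a branch of negative gain would increase the surplus, which gives (a). Part (b) follows from $0\le\phi(K_y)\le\phi(K)$. The gain in (c) is $\phi(K)-\phi(K_p)$.

For (d), consider a vertex $v$ with $j$ stubs and degree at least $B_v-2$. At least $49$ of its branches contain no stub. Delete the $j$ of them with the least gain. In total we lose at most $\frac3{49}\phi(K)\le\frac1{14}\phi(K)$. \qed
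\end{proof}

\subsection{Algorithm}

We maintain a spanning forest of $G$ with degrees at most $B_v$, initially without edges. Its components are called \emph{pieces}. A vertex that is removed from a piece becomes a piece by itself.

A \emph{round} first replaces every piece that is not pruned by a best subtree. It then sorts the pieces so that $\phi(K_1)\le\dots\le\phi(K_m)$ and sets
\[t_i=t(K_i)=\phi(K_i)/21.\]
Step $i$ of the round prices the vertices of $K_i$ and runs two tests. If a test succeeds, we improve the forest (Lemma~\ref{lem:improve}) and begin a new round. Otherwise we grow a moat around $K_i$ and go to step $i+1$. If all $m$ steps are completed, we output~$K_m$.

\paragraph{Moats.}
Before step $i$ the vertices of $K_1,\dots,K_{i-1}$ are partitioned into \emph{moats}, each a union of pieces. A moat $D$ has a radius $t(D)\le t_i$. Every vertex $x$ has a \emph{load} $\ell(x)$, which is zero outside the moats.

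Let $G_i$ be the subgraph of $G$ induced by $K_1\cup\dots\cup K_i$, with each moat contracted to one node. An edge $xy$ of $G_i$ has the \emph{reduced cost}
\[\bar c(xy)=\max\{0,\ c(xy)-\ell(x)-\ell(y)\}.\]
For distinct nodes $x,y$ of $G_i$, let $P(x,y)$ be a path of least reduced cost among the $x$--$y$ paths whose interior nodes are all moats. Let $d(x,y)$ be its reduced cost, or $\infty$ if there is no such path.

\paragraph{Prices.}
Write $K=K_i$. The \emph{base price} of $v\in K$ is $0$ if $\deg_K(v)<B_v$. Otherwise it is the second smallest gain of a branch at $v$. We assign prices $\lambda(v)$ one vertex at a time. For distinct priced vertices $x,y$ let
\[L(x,y)=d(x,y)+\lambda(x)+\lambda(y).\]
The \emph{offer} of an unpriced vertex $v$ is the minimum of its base price and of $2L(x,y)$ over all priced $x,y$ such that $v$ is interior to $K[x,y]$. A vertex $v$ with the least offer receives this offer as its price. It also receives a \emph{cascade} $C(v)$:
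\begin{itemize}
\item If $\lambda(v)$ equals the base price, then $C(v)=\{v\}$.
\item Otherwise take, among the pairs attaining the offer, one that minimizes $|C(x)|+|C(y)|$. We call it the \emph{pair of $v$} and put $C(v)=\{v\}\cup C(x)\cup C(y)$.
\end{itemize}
The \emph{span} $S(v)$ is the smallest subtree of $K$ containing $C(v)$. The \emph{links} of $v$ are the paths $P(x,y)$ for the pairs $(x,y)$ of the vertices of $C(v)$.

\paragraph{Tests.}
Each time a vertex has been priced, we look for one of the following.
\begin{itemize}
\item \emph{Attachment:} a priced vertex $x$ and a moat $D$ with $\lambda(x)+d(x,D)<6t(D)$.
\item \emph{Exchange:} priced vertices $x,y$ with disjoint spans, and a subpath $K[p,q]$ of the path of $K$ from $S(x)$ to $S(y)$, with $s(p,q)>L(x,y)$.
\end{itemize}
If a test succeeds, we choose its witness with $|C(x)|$, respectively $|C(x)|+|C(y)|$, as small as possible. Its \emph{main path} is $P(x,D)$, respectively $P(x,y)$.

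\paragraph{Growth.}
Suppose that all of $K_i$ is priced and no test has succeeded. Let $\rho$ denote the distance from the set $K_i$ in $G_i$ under the reduced costs. We merge $K_i$ and all moats $D$ with $\rho(D)\le t_i$ into a new moat of radius $t_i$. Loads increase by $t_i$ on $K_i$ and by $t_i-\rho(D)$ on each absorbed moat $D$.

\subsection{Analysis}

\begin{theorem}[Lagrangian multiplier preservation]\label{thm:lmp}
In time polynomial in the input size and in $\pi(V)$, the algorithm finds a tree $T$ with degrees at most $51b_v+2$ such that
\[c(T)+\pi(V\setminus T)\le121\,c(T^*)+\pi(V\setminus T^*)\]
for every tree $T^*$ with degrees at most $b_v$.
\end{theorem}

The proof has two parts. We first show that reduced costs can really be achieved, so that a successful test improves the forest. We then use the moats and prices of the last round to bound what $T^*$ can collect.

By Fact~\ref{fact}(a), every $v\in K_i$ has $\lambda(v)\le\phi(K_i)/(B_v-1)\le3t_i$. Hence, if step $i$ is completed, the failed attachment test gives $6t(D)\le\rho(D)+3t_i$ for every moat $D$ of $G_i$. In particular,
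\begin{equation}\label{eq:small}
2t(D)\le t_i+\rho(D).
\end{equation}
By induction over the steps, \eqref{eq:small} implies
\begin{equation}\label{eq:load}
\ell(x)\le2t(D)\qquad\text{for every current moat $D$ and every $x\in D$.}
\end{equation}

The following lemma is the degree-bounded form of the pruning principle. A moat that is touched supplies pieces which pay for the loads on the touching edges.

\begin{lemma}\label{lem:moat}
Let $D$ be a moat with $j\in\{1,2,3\}$ stubs at vertices $x_1,\dots,x_j$. There are a family $\mathcal K$ of pieces in $D$ that contains all the stubs, and a set $J$ of edges joining these pieces into a tree, such that each piece meets at most three stubs and edges of $J$ altogether, and
\[
c(J)+\sum_{h=1}^j\ell(x_h)\le9\sum_{K'\in\mathcal K}t(K')+6(j-2)\,t(D).
\]
They can be found in polynomial time.
\end{lemma}
\begin{proof}
We use induction on the step $i$ that formed $D$. Let $t=t_i$, and let $\ell'$ denote the loads before that step. In $G_i$ contract $K_i$ to a root and fix a shortest-path tree. Let $Y$ be the union of its paths from the root to the nodes containing the stubs, and let $\rho_h$ be the length of the $h$-th path. All nodes of $Y$ lie in $D$.

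Give each node of $Y$ the original stubs in it, and one stub for each incident edge of $Y$. The root gets between $1$ and $j$ stubs. Every other node $D'$ gets some number $j_{D'}\ge2$ of stubs, and counting edges gives $\sum_{D'}(j_{D'}-2)\le j-1$.

Let $\Sigma$ be the sum of $\ell'$ over all stubs of the non-root nodes. We have $\ell'=0$ on $K_i$, $\ell(x_h)=\ell'(x_h)+t-\rho_h$, and $c(xy)\le\bar c(xy)+\ell'(x)+\ell'(y)$. Therefore
\begin{equation}\label{eq:Y}
c(Y)+\sum_h\ell(x_h)\le\bar c(Y)+\sum_h(t-\rho_h)+\Sigma .
\end{equation}

Suppose first that $j_{D'}\le3$ for all $D'$. Apply the induction hypothesis to every $D'$, and add the piece $K_i$ and the edges of $Y$. We have $\bar c(Y)\le\sum_h\rho_h$ and $t(D')\le t$. So the left-hand side in the lemma is at most
\[9\sum_{K'\in\mathcal K\setminus\{K_i\}}t(K')+jt+6(j-1)t.\]
This suffices, because $j+6(j-1)\le9+6(j-2)$ for $j\le3$.

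Otherwise $j=3$ and one node $D'$ has four stubs. Then all three paths pass through $D'$, and all other non-root nodes have two stubs. Delete from $Y$ everything above $D'$, including the root, so that $D'$ keeps three stubs. Inequality~\eqref{eq:Y} holds for the new $Y$, and now $\bar c(Y)\le\sum_h(\rho_h-\rho(D'))$. Apply the induction hypothesis to the remaining nodes. The left-hand side in the lemma is at most
\[9\sum_{K'\in\mathcal K}t(K')+3(t-\rho(D'))+6t(D').\]
By~\eqref{eq:small}, the last two terms sum to at most $6t$. \qed
\end{proof}

The next lemma says that a slot at $v$ can be freed at a loss of at most $\lambda(v)$. Its proof adapts the argument of~\cite{FR} and is given in Appendix~\ref{app}.

\begin{lemma}\label{lem:price}
The following hold in step $i$, where $K=K_i$.
\begin{enumerate}
\item[(a)] Let $v$ be priced, and optionally fix a vertex $z\in K\setminus S(v)$. We can add the links of $v$ to $K$, delete some edges of $S(v)$, and delete some branches that hang from $S(v)$ and avoid both $S(v)$ and $z$, with the following result. The vertices of $S(v)$ are connected by the links and the remaining edges of $S(v)$. Every remaining $w\in K$ has degree at most $B_w$, and $v$ has degree less than $B_v$. The reduced cost of the links plus the gain of the deleted branches is at most $\lambda(v)$.
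\item[(b)] If a test succeeds, then each moat lies on at most one of the following paths: the main path, the links of $x$ and, for an exchange, the links of $y$.
\item[(c)] If the step is completed, then for all distinct $x,y\in K$, every subpath of $K[x,y]$ has saving at most $2L(x,y)$ and every vertex of $K[x,y]$ has price at most $2L(x,y)$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:improve}
If a test succeeds, we can find in polynomial time a spanning forest with degrees at most $B_v$, non-negative surpluses, and a larger value of $\sum_K\phi(K)^2$.
\end{lemma}
\begin{proof}
Let $K=K_i$. For an attachment, apply Lemma~\ref{lem:price}(a) to $x$ and add the main path. For an exchange, keep only the components $K_p\supseteq S(x)$ and $K_q\supseteq S(y)$. Apply Lemma~\ref{lem:price}(a) to $x$ with $z=q$, which changes only $K_p$, and to $y$ with $z=p$, which changes only $K_q$. Then add the main path. In both cases we obtain a connected subgraph of $G_i$ that respects the bounds $B_w$ on $K$.

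By Lemma~\ref{lem:price}(b), each moat in this subgraph has two incident edges, except that the target $D$ of an attachment has one. Treat the ends of these edges as stubs and expand the moats by Lemma~\ref{lem:moat}. Let $\mathcal K$ be the family of all pieces so obtained, and trim each of them by Fact~\ref{fact}(d). A spanning tree $K^+$ of the result has degrees at most $B_v$.

Each added path edge costs at most its reduced cost plus the loads of its ends, and Lemma~\ref{lem:moat} accounts for these loads. A piece $K'\in\mathcal K$ contributes at least $\frac{13}{14}\phi(K')-9t(K')=\frac12\phi(K')$. Hence
\[
\phi(K^+)\ge\phi(K)+\frac12\sum_{K'\in\mathcal K}\phi(K')+
\begin{cases}6t(D)-\lambda(x)-d(x,D)&\text{(attachment),}\\ s(p,q)-L(x,y)&\text{(exchange).}\end{cases}
\]
The last term is positive. Since $0\le\phi(K')\le\phi(K)$, we get
\[\phi(K^+)^2>\phi(K)^2+\sum_{K'\in\mathcal K}\phi(K')^2 .\]
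Replace $K$ and the pieces of $\mathcal K$ by $K^+$ and single vertices. \qed
\end{proof}

The potential $\sum_K\phi(K)^2$ is an integer between $0$ and $\pi(V)^2$, and pruning does not decrease it. So there are at most $\pi(V)^2+1$ rounds, each taking polynomial time.

From now on we consider the last round. We must show that
\[\pi(T^*)\le\phi(K_m)+121\,c(T^*).\]
If $T^*$ is a single vertex, this holds because the pieces are pruned. Otherwise let $W$ be a closed walk that traverses each edge of $T^*$ twice, and let
\[\Lambda=\sum_{v\in T^*}b_v\lambda(v).\]

For a piece $K_i$ that meets $T^*$, cut $W$ at every visit to a vertex of $K_i$. The resulting walks are the \emph{segments} of $K_i$. A segment is \emph{inner} if it stays within the moat formed in step $i$, and \emph{outer} otherwise. Let $o_i$ be the number of outer segments, with $o_i=0$ if $K_i$ misses $T^*$.

\begin{lemma}\label{lem:outer}
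$\sum_io_i\,\phi(K_i)\le21\,c(T^*)+7\Lambda$.
\end{lemma}
\begin{proof}
For $\tau\in[0,t_i]$, let $X_i(\tau)$ be the union of $K_i$ and the moats $D$ with $\rho(D)\le\tau$ in step $i$. For an edge $e$, let $z(e)$ be the sum over $i$ of the measure of those $\tau$ for which $e$ has exactly one end in $X_i(\tau)$. An outer segment of $K_i$ leaves and re-enters every $X_i(\tau)$. As $W$ uses each edge twice, $\sum_io_it_i\le\sum_{e\in T^*}z(e)$.

An edge inside a piece has $z(e)=0$. Now let $e=xu$ with $u\in K_i$ and $x$ in an earlier piece. Until both ends lie in one moat, the amount of $z(e)$ accumulated so far equals $\ell(x)+\ell(u)$. Just before step $i$ it equals $\ell(x)$.

If $\ell(x)>c(e)$ at that moment, then the moat $D$ containing $x$ has $d(u,D)=0$. The failed attachment test and~\eqref{eq:load} then give $\ell(x)\le2t(D)\le\lambda(u)/3$. From step $i$ on, the values of $\rho$ at the two ends differ by at most the current $\bar c(e)$, so a step adds at most $\bar c(e)$ to $z(e)$. Therefore $z(e)\le\max\{c(e),\lambda(u)/3\}$.

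Summing over $T^*$ yields $\sum_io_it_i\le c(T^*)+\Lambda/3$, and $\phi(K_i)=21t_i$. \qed
\end{proof}

We give each segment of a piece $K$, say from $x$ to $y$, a \emph{weight}. An outer segment has weight $\phi(K)$. An inner segment has weight $2L(x,y)$ if $x\ne y$, and $0$ otherwise. By Lemma~\ref{lem:price}(c) and Fact~\ref{fact}, the weight of a segment with $x\neq y$ bounds all savings and prices along $K[x,y]$. Let $H(K)$ be the total weight of the segments of $K$.

\begin{lemma}\label{lem:weight}
$\sum_KH(K)\le25\,c(T^*)+11\Lambda$.
\end{lemma}
\begin{proof}
An inner segment of $K_i$ from $x$ to $y\ne x$ gives a walk in $G_i$ whose interior nodes are moats. So $d(x,y)$ is at most the cost of those edges of the segment whose ends first lie in a common moat after step $i$. This happens to an edge in at most one step. Hence the values $d(x,y)$ of all inner segments of all pieces sum to at most $2c(T^*)$.

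The walk $W$ visits $v$ at most $b_v$ times, so the prices of all segment ends sum to at most $2\Lambda$. Thus the inner segments weigh at most $4c(T^*)+4\Lambda$. Lemma~\ref{lem:outer} bounds the outer ones. \qed
\end{proof}

It remains to cancel $\Lambda$. This is where the relaxed degree bounds are used: a vertex with a high price has many valuable branches, and $T^*$ either misses them or pays to reach them.

\begin{lemma}\label{lem:piece}
Let $K$ be a piece for which $A=V(K)\cap V(T^*)$ is non-empty. Then
\[\pi(A)+\sum_{v\in A}(B_v-2)\lambda(v)\le\phi(K)+4H(K).\]
\end{lemma}
\begin{proof}
Let $K^*$ be the smallest subtree of $K$ containing $A$. Its \emph{key vertices} are the vertices of $A$ and those of degree at least three in $K^*$. They cut $K^*$ into \emph{key paths}. For a key path $Q$, let $\mu(Q)$ be the maximum of its saving $s(Q)$ and the prices of its two ends.

Let $K^v$ be the component of $v$ after the edges of $K^*$ are deleted from $K$. By the definition of savings,
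\[\phi(K)=\sum_{v\text{ key}}\phi(K^v)-\sum_Qs(Q).\]
Every $\phi(K^v)$ is non-negative. If $\lambda(v)>0$, then $v$ has $B_v$ branches, and all but at most one of them have gain at least $\lambda(v)$. So for all $v\in A$,
\[\phi(K^v)\ge\pi_v+(B_v-1-\deg_{K^*}(v))\,\lambda(v).\]
Root $K^*$ at a vertex of $A$. Each $v\in A$ is the upper end of at least $\deg_{K^*}(v)-1$ key paths, whence $\sum_{v\in A}(\deg_{K^*}(v)-1)\lambda(v)\le\sum_Q\mu(Q)$. Together,
\[\pi(A)+\sum_{v\in A}(B_v-2)\lambda(v)\le\phi(K)+2\sum_Q\mu(Q).\]

We finish by showing $\sum_Q\mu(Q)\le2H(K)$. Fix $\tau>0$ and suppose that $N\ge1$ key paths have $\mu(Q)>\tau$. Replace each of them by an edge and contract the other key paths. This gives a tree with $N+1$ nodes. Every node without a vertex of $A$ has degree at least three, so such nodes are fewer than the leaves. Hence more than $(N+1)/2$ nodes contain a vertex of $A$.

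The closed walk $W$ visits all of $A$. So more than $(N+1)/2$ segments of $K$ have their ends $x,y$ in different nodes. For each of them $K[x,y]$ contains a key path with $\mu(Q)>\tau$, so its weight exceeds $\tau$. Integrating over $\tau$ gives the claim. \qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm:lmp}]
If $K_i$ meets $T^*$ and $o_i=0$, then $T^*$ lies in the moat formed in step $i$. In that case $K_i$ is the last piece that meets $T^*$. So by Lemma~\ref{lem:outer} the pieces that meet $T^*$ have total surplus at most $\phi(K_m)+21c(T^*)+7\Lambda$. Sum Lemma~\ref{lem:piece} over these pieces and use Lemma~\ref{lem:weight} and $B_v-2=51b_v$:
\[
\pi(T^*)+51\Lambda\le\phi(K_m)+21c(T^*)+7\Lambda+4\bigl(25c(T^*)+11\Lambda\bigr).
\]
The terms with $\Lambda$ cancel, leaving $\pi(T^*)\le\phi(K_m)+121c(T^*)$. \qed
\end{proof}

\section{Combination with Lagrangian relaxation}

Theorem~\ref{thm:lmp} does not multiply the penalties. This allows us to meet the quota in full.

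\begin{theorem}\label{thm:main}
For Bounded-degree Steiner $k$-Tree one can find in deterministic polynomial time a tree with at least $k$ terminals, cost at most $375\,OPT$ and degrees at most $102b_v+4$. Without costs, degrees at most $51b_v+2$ suffice. In particular, Minimum-degree Steiner $k$-Tree has a $52$-approximation.
\end{theorem}

Let $T^*$ be an optimal tree. We may assume $k\ge2$.

\subsection{The version without costs}
Apply Theorem~\ref{thm:lmp} with $c=0$, penalty $1$ on terminals and penalty $0$ elsewhere. The output misses no more terminals than $T^*$ does. To minimize the degree, first check whether a single edge is a solution. Otherwise $\Delta^*\ge2$, and we try the uniform bounds $b=2,3,\dots$ until the output has at least $k$ terminals. Its degree is at most $51\Delta^*+2\le52\Delta^*$.

\subsection{Two trees}
Guess a vertex $r$ of $T^*$ and a number $M$ with $OPT\le M\le2\,OPT$. It suffices to try $0$ and the numbers $2^jc(e)$ for $e\in E$ and $0\le j\le\lceil\log_2n\rceil$, and to return the cheapest tree with at least $k$ terminals that is found. If $M=0$, we keep the edges of cost zero and proceed as above.

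Otherwise delete all vertices at distance more than $M$ from $r$, and use the costs $c'(e)=\lfloor nc(e)/M\rfloor$. Put
\[Z=121\,c'(T^*)\le121\,n\,OPT/M\le121n.\]
For $j=1,\dots,121n+1$, let $T_j$ be the tree given by Theorem~\ref{thm:lmp} for penalty $j$ on each terminal. Let $T_0$ consist of $r$ alone. If $T_j$ has $k_j$ terminals, then
\begin{equation}\label{eq:lag}
c'(T_j)\le Z+j(k_j-k).
\end{equation}
For $j=121n+1$ this forces $k_j\ge k$. Let $j$ be the first index with $k_j\ge k$, so $j\ge1$. Put $q=k-k_{j-1}$ and $N=k_j-k_{j-1}$, so that $1\le q\le N$.

Inequality~\eqref{eq:lag} for $j-1$ gives $c'(T_{j-1})\le Z$ and $jq\le Z+n$. Inequality~\eqref{eq:lag} for $j$ then gives
\[
\frac qN\,c'(T_j)\le\frac qN\,Z+\Bigl(1-\frac qN\Bigr)jq\le Z+n.
\]

\subsection{Combining the two trees}
Choose $N$ terminals of $T_j$ that are not in $T_{j-1}$, and mark one visit to each on an Euler tour of the doubled tree $T_j$. By averaging, some $q$ cyclically consecutive marks lie on a part of the tour of $c'$-cost at most $2\frac qNc'(T_j)$. This part traces a subtree $T'$ of $T_j$ with $c'(T')\le2Z+2n$.

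Together, $T_{j-1}$ and $T'$ contain at least $k$ terminals. Each has fewer than $n$ edges, so
\[c(T_{j-1})+c(T')\le\frac Mn\,(3Z+4n)\le363\,OPT+4M.\]
If the two trees intersect, output a spanning tree of their union. Otherwise join them by a shortest path whose interior avoids both. It costs at most $2M$, since every vertex is within distance $M$ of $r$. In either case the degrees are at most $2B_v=102b_v+4$, and the cost is at most $363\,OPT+6M\le375\,OPT$. This proves Theorem~\ref{thm:main}.

\appendix
\section{Priced chains of swaps}\label{app}

We prove Lemma~\ref{lem:price}. Prices are assigned in non-decreasing order, because pricing $v$ only creates offers $2L(v,y)\ge\lambda(v)$. We view $C(v)$ as a binary tree in which the children of a vertex are the two members of its pair. If $v$ has the pair $(x,y)$, then $S(v)=S(x)\cup K[x,y]\cup S(y)$. We prove three facts by induction in the order of pricing.

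\begin{fact}\label{f:sep}
If $v$ has the pair $(x,y)$, then $S(x)$ and $S(y)$ lie in different branches at~$v$.
\end{fact}
\begin{proof}
As $v$ is interior to $K[x,y]$, it suffices to show that $v$ is in neither span. Suppose $v\in S(x)$. Then $v$ lies on $K[x',y']$ for the pair $(x',y')$ of some vertex of $C(x)$. It is interior to this path, since $x'$ and $y'$ were priced before $v$. We have $L(x',y')\le\lambda(x)\le L(x,y)$ and $|C(x')|+|C(y')|<|C(x)|$. This contradicts the choice of $(x,y)$. The case $v\in S(y)$ is symmetric. \qed
\end{proof}

\begin{fact}\label{f:span}
Every path in $S(v)$ has saving at most $\lambda(v)$.
\end{fact}
\begin{proof}
There is nothing to prove unless $v$ has a pair $(x,y)$. By Fact~\ref{f:sep}, a path in $S(v)$ splits into at most three parts: one in $S(x)$, one on the path from $S(x)$ to $S(y)$, and one in $S(y)$. The exchange test failed for $x,y$ before $v$ was priced, so the middle part has saving at most $L(x,y)$. By Fact~\ref{fact}(b) and induction, the whole path has saving at most $\lambda(x)+L(x,y)+\lambda(y)\le2L(x,y)=\lambda(v)$. \qed
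\end{proof}

Call two priced vertices $x,y$ with disjoint spans a \emph{minimal} pair if every other $(x',y')\in C(x)\times C(y)$ has $L(x',y')>L(x,y)$. The pair of a vertex $v$ is minimal. Indeed, by Fact~\ref{f:sep} every such $(x',y')$ also makes an offer to $v$, and it has smaller cascades.

\begin{fact}\label{f:links}
No two links of a vertex share a moat. If $(x,y)$ is a minimal pair, then no moat lies on two of the following paths: $P(x,y)$, the links of $x$, the links of~$y$.
\end{fact}
\begin{proof}
The first statement for $v$ follows from the second statement for the pair of $v$. To prove the second, assume the first for $x$ and $y$. If a link of $x$ passes through a moat $D$, then an end $x'\in C(x)\setminus\{x\}$ of this link satisfies
\begin{equation}\label{eq:link}
\lambda(x')+d(x',D)\le\lambda(x).
\end{equation}
If $D$ also lies on $P(x,y)$, then going through $D$ shows $L(x',y)\le L(x,y)$. If $D$ also lies on a link of $y$, take $y'$ as in~\eqref{eq:link}. Then $L(x',y')\le\lambda(x)+\lambda(y)\le L(x,y)$. Both conclusions contradict minimality, and the remaining case is symmetric. \qed
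\end{proof}

\begin{proof}[of Lemma~\ref{lem:price}]
(a) For every $w\in C(v)$ that has a pair $(x,y)$, add the link $P(x,y)$ and delete the first edge of $K[w,x]$. By Fact~\ref{f:sep} this edge lies on the path from $S(x)$ to $S(y)$. By induction each of these two spans stays connected, and the link joins them. So $S(w)$ stays connected.

Each vertex of $C(v)\setminus\{v\}$ gains one edge, and no other vertex of $K$ gains any. Each vertex of $C(v)$ that has a pair loses at least one edge. It remains to free a slot at each leaf $u$ of the cascade with $\deg_K(u)=B_u$. This includes $u=v$ when $C(v)=\{v\}$.

Such a leaf is priced at its base price, so it has two branches of gain at most $\lambda(u)$. We claim that any such branch $Q$ avoids $S(v)$. Otherwise $Q$ contains a vertex $u'\in C(v)$. Let $w$ be the lowest common ancestor of $u$ and $u'$ in the cascade. Either $w=u'$, or $w$ lies on $K[u,u']$ by Fact~\ref{f:sep}. In both cases $w\in Q$.

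Since $w$ has a pair, its base price exceeds $\lambda(w)$. Hence at least $B_w-2\ge2$ branches at $w$ avoid $u$ and have gain more than $\lambda(w)$. By Fact~\ref{f:span}, $s(u,w)\le\lambda(w)$. By Fact~\ref{fact}(c), the gain of $Q$ exceeds $2\lambda(w)-\lambda(w)\ge\lambda(u)$. This contradiction proves the claim.

At least one of the two branches at $u$ also avoids $z$, and we delete it. Now all degrees are as required. The loss at a leaf $u$ is at most $\lambda(u)$. By induction, the loss in the cascade of a vertex $w$ with the pair $(x,y)$ is at most $d(x,y)+\lambda(x)+\lambda(y)\le\lambda(w)$.

(b) Consider an exchange. For $(x',y')\in C(x)\times C(y)$, the path from $S(x')$ to $S(y')$ still contains $K[p,q]$. As the witness has the smallest cascades, $(x,y)$ is minimal, and Fact~\ref{f:links} applies.

Consider an attachment. If a link of $x$ shared a moat with $P(x,D)$, then~\eqref{eq:link} would give $x'\in C(x)\setminus\{x\}$ with $\lambda(x')+d(x',D)\le\lambda(x)+d(x,D)$. This contradicts the choice of $x$. The links of $x$ share no moat with each other by Fact~\ref{f:links}.

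(c) If $S(x)$ and $S(y)$ are disjoint, the bound on the savings follows as in Fact~\ref{f:span}. If they intersect, a subpath of $K[x,y]$ splits into at most two parts, one in each span. Its saving is then at most $\lambda(x)+\lambda(y)$.

Finally let $v\in K[x,y]$. If $v$ was priced after both $x$ and $y$, its offer was at most $2L(x,y)$. Otherwise $\lambda(v)\le\max\{\lambda(x),\lambda(y)\}\le2L(x,y)$. \qed
\end{proof}

\end{document}
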